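\documentclass[a4paper,12pt]{article}

\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[itemize,enumerate]{itemsep=4pt,topsep=4pt,parsep=0pt}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\title{Crossing probabilities with minimal symmetry}
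\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove a Russo-Seymour-Welsh theorem for positively associated
  planar percolation that is invariant under a single translation. No
  reflection, rotation or independence is assumed. We also determine
  when the theorem holds scale by scale on a periodic graph: this is
  the case exactly when the symmetry group contains a rotation of
  order at least three.
\end{abstract}

\section*{Introduction}

A Russo-Seymour-Welsh (RSW) theorem turns crossings of rectangles in
the easy direction into crossings in the hard direction. The original
arguments for Bernoulli percolation \cite{Rus78,SW78} rest on
independence, positive association and symmetry. In this paper we ask
how much symmetry is needed once independence has been given up.

The role of independence was clarified through the study of Voronoi
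percolation. Bollob\'as and Riordan \cite{BR06} obtained hard crossings
along a sequence of scales. Tassion \cite{Tas16} obtained them at all
scales, assuming that squares are crossed at all scales. His proof uses
positive association, an asymptotic independence property, and
invariance under translations, a quarter turn and a reflection.
K\"ohler-Schindler and Tassion \cite{KT23} then removed independence
altogether. For every positively associated measure with all the
symmetries of $\Z^2$, they bound the probability of a hard crossing in
terms of that of an easy crossing at the same scale. To our knowledge,
this is the strongest general result so far. For critical Voronoi
percolation itself, a proof of Cardy's formula has recently been
announced \cite{Ope26}.

In both \cite{Tas16} and \cite{KT23}, paths are forced to meet by
intersecting an event with its mirror image. These theorems therefore
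do not cover chiral models, nor layered media whose law changes from
one row to the next. An RSW-type lemma with very little symmetry was
proved by Bollob\'as and Riordan \cite{BR10}, but it concerns doubly
periodic models built from independent variables.

We consider a random set $\omega\subset\R^2$ of black points. It is
either a \emph{lattice model} (a bond percolation on a planar graph of
bounded geometry) or a non-degenerate \emph{continuum model} (a random
open set, as in Voronoi percolation). Precise definitions are given in
Section~\ref{sec:setting}. We make two assumptions.
\begin{description}
\item[\it (i) Positive association.] Any two increasing events satisfy
  $\PP[\cE\cap\cF]\ge\PP[\cE]\PP[\cF]$.
\item[\it (ii) One translation.] The sets $\omega$ and $\omega+(1,0)$
  have the same law.
\end{description}
An \emph{$\ell\times w$ rectangle} is the image of $[0,\ell]\times[0,w]$
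under an isometry of the plane. Its \emph{ends} are the images of
$\{0\}\times[0,w]$ and $\{\ell\}\times[0,w]$, and it is \emph{crossed} if
it contains a black path between its ends. Let $f_s(\rho)$ be the
infimum, and $\bar f_s(\rho)$ the supremum, of the crossing
probabilities of all $\rho s\times s$ rectangles. Our main result is the
following.

\begin{theorem}\label{thm:main}
  Assume (i) and (ii). If $\liminf_{s\to\infty}f_s(\kappa)>0$ for some
  $\kappa>0$, then $\liminf_{s\to\infty}f_s(\rho)>0$ for every $\rho>0$.
\end{theorem}

The same assumptions suffice for probabilities close to one.

\begin{theorem}\label{thm:high}
  Assume (i) and (ii). If $\lim_{s\to\infty}f_s(\kappa)=1$ for some
  $\kappa>0$, then $\lim_{s\to\infty}f_s(\rho)=1$ for every $\rho>0$.
\end{theorem}

With a rotation, it is enough to know that one rectangle is crossed, at
one scale. In particular, the theorem of \cite{KT23} holds without
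reflection symmetry.

\begin{theorem}\label{thm:rot}
  Fix a graph $G$ and $\kappa,\rho>0$. There exist $s_0$ and an
  increasing homeomorphism $\psi$ of $[0,1]$ with the following
  property. For every lattice model on $G$ that satisfies (i) and (ii)
  and is invariant under a rotation of angle $\pi/2$ or $2\pi/3$,
  \[
    f_s(\rho)\ge\psi\big(\bar f_s(\kappa)\big)\quad\text{for all }s\ge s_0.
  \]
  Moreover, for some $C>0$, we have $\psi(p)=p^{C+o(1)}$ as $p\to0$, and
  $1-\psi(p)=(1-p)^{1/C+o(1)}$ as $p\to1$.
\end{theorem}

One would like a common generalization of these results, namely the
one-scale bound $f_s(\rho)\ge\psi(f_s(\kappa))$ without any rotation. The
infimum on the right-hand side already excludes the example of parallel
lines given in \cite{KT23}. We show that this bound is nevertheless
false, in a strong sense.

\begin{theorem}\label{thm:counter}
  Let $G$ be a connected doubly periodic graph, and let $\Gamma$ be a
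  group of isometries of $G$ containing no rotation of order larger
  than $2$. Let $0<\kappa<1<\rho$ and $\eps>0$. For every $s$ large
  enough, there exists a positively associated, $\Gamma$-invariant
  lattice model on $G$ such that
  \[
    f_s(\kappa)\ge1-\eps\quad\text{and}\quad\bar f_s(\rho)\le\eps.
  \]
\end{theorem}

For instance, $G$ may be $\Z^2$, and $\Gamma$ may be generated by the
translations and the reflections in both axes. A rotation preserving a
doubly periodic graph has order $1$, $2$, $3$, $4$ or $6$. Hence
Theorems~\ref{thm:rot} and~\ref{thm:counter} decide the one-scale
statement for every wallpaper group.

\begin{description}
\item[Remark 1.] None of the hypotheses of Theorem~\ref{thm:main} can
  be dropped, even on $\Z^2$. If exactly the horizontal edges are
  black, the conclusion fails, so one orientation of rectangles is not
  enough. Choosing between the horizontal and the vertical edges with a
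  fair coin shows that (i) is needed. For (ii), color black all the
  edges except those that meet a bi-infinite von Koch curve. This curve
  has no long, nearly straight piece, so $f_s(\kappa)=1$ for small
  $\kappa$ and large $s$. No black circuit surrounds a point of the
  curve, so $f_s(4)=0$.
\item[Remark 2.] For Voronoi percolation, all $\rho s\times s$
  rectangles have the same crossing probability, and
  Theorems~\ref{thm:main} and~\ref{thm:high} contain Theorems~1 and~2
  of \cite{Tas16}. Theorem~\ref{thm:rot} gives the box-crossing
  property for self-dual chiral models. An example is any positively
  associated coloring of the vertices of a periodic triangulation whose
  law is invariant under the translation, the rotation and the exchange
  of colors. Without a rotation, we do not claim that self-duality
  implies the hypothesis of Theorem~\ref{thm:main}.
\item[Remark 3.] Transporting an estimate upward from a good scale is
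  the strategy of \cite{Tas16}. The idea of doing so with no loss and
  no independence is due to \cite{KT23}: our arches are variants of
  their bridges, and Proposition~\ref{prop:cascade} adapts their
  cascade of quasi-crossings. The main new step is
  Lemma~\ref{lem:fork}, where the differentiability of Lipschitz
  functions takes the place of reflections and rotations. The rapidly
  oscillating shears of Section~\ref{sec:counter} are in the spirit of
  the Anosov-Katok method \cite{AK70}.
\end{description}

\section{Positively associated percolation}\label{sec:setting}

\subsection{Definitions and notation}

\paragraph{Models.}
A \emph{graph} $G$ is drawn in the plane with straight, non-crossing
edges. We assume that it is invariant under translation by $(1,0)$, and
that the number of edges meeting a unit disc is bounded. In a lattice
model on $G$, the set $\omega$ is the union of a random set of edges,
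called black. Edges contain their endpoints. In a continuum model,
$\omega$ is a random open set. In both cases, the points outside
$\omega$ are \emph{white}.

A continuum model is \emph{non-degenerate} if the probabilities that
$z+[0,1]^2$ is entirely black, and that it is entirely white, are
bounded away from $0$ uniformly in $z$. This is assumed in
Theorems~\ref{thm:main} and~\ref{thm:high}, but in none of the
intermediate statements. Assumptions (i) and (ii) are in force until
the end of Section~\ref{sec:two}.

\paragraph{Paths and events.}
Paths are continuous, and need not be injective. A subpath may be
traversed in either direction. The \emph{extent} of a path in a given
direction is the length of its projection on that direction. For any
deterministic family of compact sets, the event that $\omega$ contains
a member of the family is increasing. It is measurable, since the
members can be replaced by finite unions of edges or of rational discs.
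Unless stated otherwise, a \emph{translate} of an event is a horizontal
translate by an integer.

\paragraph{Likelihood.}
To treat small and large probabilities together, we use the increasing
homeomorphism $\lambda:[0,1]\to[0,\infty]$ given by
\[
  \lambda(p)=\frac{1-\log(1-p)}{1-\log p}.
\]
It satisfies $\lambda(1-p)=1/\lambda(p)$. We call
$\lambda[\cE]=\lambda(\PP[\cE])$ the \emph{likelihood} of $\cE$. Let
$F(\ell,w)$ be the infimum, and $\bar F(\ell,w)$ the supremum, of the
crossing likelihoods of all $\ell\times w$ rectangles. Both are
non-increasing in $\ell$ and non-decreasing in $w$. We fix an integer
$K\ge1$, and measure easy crossings by
\[
  e(t)=F(t,Kt)\quad\text{and}\quad e(r,s)=\inf_{r\le t\le s}e(t).
\]
The constants $c_i,C_i\in(0,\infty)$ depend only on $K$, unless stated
otherwise. We write $x\gtrsim y$ if $x\ge cy$ for such a constant $c$.
Any further dependence is shown by a subscript.

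\subsection{Standard ingredients}

The next lemma restates positive association and the square root trick.
We use it without reference whenever we take the intersection or the
union of a bounded number of increasing events.

\begin{lemma}\label{lem:fkg}
  If $\cE_1,\dots,\cE_k$ are increasing, then
  \[
    \lambda\Big[\bigcap_i\cE_i\Big]\ge k^{-2}\min_i\lambda[\cE_i]
    \quad\text{and}\quad
    \lambda\Big[\bigcup_i\cE_i\Big]\le k^{2}\max_i\lambda[\cE_i].
  \]
\end{lemma}

\begin{proof}
  We have $1-\log p^k\le k(1-\log p)$. Since $1-p^k\le k(1-p)$, we also
  have
  \[
    1-\log(1-p)\le1-\log(1-p^k)+\log k\le k\big(1-\log(1-p^k)\big).
  \]
  Hence $\lambda(p^k)\ge k^{-2}\lambda(p)$, and (i) gives the first
  inequality. The same inequality holds for decreasing events, which
  are also positively correlated. Taking complements gives the second.
\end{proof}

\begin{lemma}\label{lem:glue}
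  Let $t\ge1$ and $\rho>0$.
  \begin{enumerate}
  \item Let $I$ be an interval of length $t$. If one rectangle
    $[x,x+2Kt]\times I$ is crossed horizontally with likelihood at least
    $a$, then every rectangle $[x',x'+\rho t]\times I$ is crossed
    horizontally with likelihood $\gtrsim_\rho\min(a,e(t))$.
  \item If all the $4Kt\times t$ rectangles with some given orientation
    are crossed with likelihood at least $a$, then
    $F(\rho t,10Kt)\gtrsim_\rho\min(a,e(2t))$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For Item~1, translate the rectangle by multiples of
  $\lfloor Kt\rfloor$. Consecutive translates overlap on a length at
  least $Kt$, and a vertical crossing of the overlap joins their
  crossings.

  For Item~2, tile the plane by a grid of $2Kt\times t$ cells with the
  given orientation. Two adjacent cells form a domino, whose ends are
  parallel to their common side. It is a $4Kt\times t$ or a
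  $2t\times2Kt$ rectangle, and its diameter is less than $5Kt$. The
  crossings of two perpendicular dominoes that share a cell intersect.
  Given a $\rho t\times10Kt$ rectangle, extend the segment joining the
  midpoints of its ends by $5Kt$ on both sides. Consider the dominoes
  containing a cell that meets this segment. If they are all crossed,
  the union of the crossings is connected, stays within $5Kt$ of the
  segment, and comes within $5Kt$ of both its endpoints. It therefore
  contains a crossing of the rectangle.
\end{proof}

\subsection{Organization of the proof of Theorem~\ref{thm:main}}

We work in horizontal strips and study arches, which are paths joining
two distant parts of the top line. Arches can be chained with
horizontal translations only, so they produce long crossings.
\begin{description}
\item[Step 1: arches or forks.] In Section~\ref{sec:fork}, we show that
  in every strip, either an arch is likely, or it is likely that two
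  black paths start far apart and cross a thinner strip at almost the
  same place.
\item[Step 2: renormalization.] In Section~\ref{sec:main}, we iterate
  this alternative down to a strip where an arch is likely, or down to
  a fixed scale. We show that the two paths can be led into this last
  strip with a likelihood that does not deteriorate with the number of
  steps, and we glue them there.
\end{description}

\section{Arches and forks}\label{sec:fork}

We begin with a deterministic statement: easy crossings cannot all
follow the horizontal translates of a single graph $x=\phi(y)$.

\begin{lemma}\label{lem:graph}
  There exists $\delta\in(0,1]$, depending only on $K$, such that the
  following holds. Let $\phi:[0,H]\to\R$ be any function, and set
  $\Phi(x,y)=x-\phi(y)$. Then $\R\times[0,H]$ contains a $t\times Kt$
  rectangle, with $\delta H\le t\le H$, such that
  $|\Phi(p)-\Phi(q)|\ge\delta H$ whenever $p$ and $q$ lie on opposite
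  ends.
\end{lemma}

\begin{proof}
  By scaling, take $H=1$. Assume that for every $n\ge3$ there is a
  function $\phi_n$, with $\phi_n(0)=0$, for which the statement fails
  with $\delta=1/n$. Considering $[0,Kt]\times[y,y+t]$, with horizontal
  ends, we get $|\phi_n(y+t)-\phi_n(y)|\le Kt+1/n$ for $t\ge1/n$. Two
  points at distance less than $1/n$ can be compared to a third one, at
  distance between $1/n$ and $2/n$ from both. Hence
  \[
    |\phi_n(y)-\phi_n(y')|\le K|y-y'|+6K/n\quad\text{for all }y,y'\in[0,1].
  \]
  By the Arzel\`a-Ascoli argument, a subsequence converges uniformly to
  a Lipschitz function $\phi$. This function has a derivative $m$ at
  some $y_0\in(0,1)$. Consider the $t\times Kt$ rectangle centered at
  $(0,y_0)$ whose ends are orthogonal to $(1,-m)$. Uniformly for $p,q$
  on opposite ends, we have
  \[
    |\Phi(p)-\Phi(q)|=t\sqrt{1+m^2}+o(t)\quad\text{as }t\to0.
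  \]
  Fix $t$ so small that the rectangle lies in the strip and that this
  quantity exceeds $t/2$. Far along the subsequence, the corresponding
  quantity for $\phi_n$ exceeds $t/4\ge1/n$. This is a contradiction.
\end{proof}

From now on, we set $M=\lceil200/\delta\rceil$ and $L=7KM$.

Let $u\ge2$ be an integer. A \emph{gate of size $u$} is a pair
$Q=(S,x)$, where $S$ is a closed horizontal strip of height $Mu$ and
$x\in\Z$. The \emph{left}, \emph{middle} and \emph{right parts} of $Q$
are the subsets of the top line of $S$ with abscissas in
\[
  (-\infty,x-2u],\qquad[x-u,x+u],\qquad[x+2u,\infty).
\]
An \emph{arch} of $Q$ is a path in $S$ from the left part to the right
part. A \emph{descent} of $Q$ is a path in $S$ from the middle part to
the bottom line. These definitions do not involve colors. By planarity,
every arch meets every descent. Let $\cA(Q)$ be the event that $Q$ has
a black arch, and set $\alpha(Q)=\lambda[\cA(Q)]$.

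More generally, let $\cA_d(S)$ be the event that a black path in $S$
joins two points of the top line with abscissas at most $0$ and at
least $d$. Thus $\cA(Q)$ is a translate of $\cA_{4u}(S)$.

\begin{lemma}\label{lem:arch}
  Let $Q=(S,x)$ be a gate, and let $H$ be the height of $S$.
  \begin{enumerate}
  \item For integers $2\le d\le D\le\rho d$, we have
    $\lambda[\cA_D(S)]\gtrsim_\rho\lambda[\cA_d(S)]$.
  \item If a horizontal rectangle of length $3KH$ contained in $S$ is
    crossed with likelihood at least $a$, then
    $\alpha(Q)\gtrsim\min(a,e(H))$.
  \item Every horizontal $4KH\times H$ rectangle in $S$ is crossed with
    likelihood $\gtrsim\alpha(Q)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Identify the top line with $\R$. Cover $[-D,0]$ by intervals
  $I\subset(-\infty,0]$ and $[d,D]$ by intervals $J\subset[d,\infty)$, all
  of length $d/4$, their number being bounded in terms of $\rho$. On
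  $\cA_d(S)$, either $\cA_D(S)$ or its translate by $-D$ occurs, or some
  $I$ is joined to some $J$ by a black path in $S$. One of these events
  has likelihood $\gtrsim_\rho\lambda[\cA_d(S)]$, and only the last case
  needs an argument. With $v=\lceil d/2\rceil$, the intervals $I$, $I+v$,
  $J$, $J+v$ are disjoint and appear in this order. Hence a path from
  $I$ to $J$ meets every path from $I+v$ to $J+v$. Intersecting the
  translates of the event by $0,v,\dots,\lceil D/v\rceil v$ gives
  $\cA_D(S)$. This proves Item~1.

  For Item~2, add two top-down crossings of $S$, with abscissas in the
  first and in the last third of the rectangle. Since $KH\ge4u+1$, where
  $u$ is the size of $Q$, a translate of $\cA(Q)$ occurs. Item~3 follows
  from Item~1 with $D=4KH+1$.
\end{proof}

We say that $Q'=(S',x')$ is \emph{inside} $Q=(S,x)$ if $S'\subset S$. In
this case, the \emph{fork} $\cY(Q,Q')$ is the event that there exist
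\begin{itemize}
\item a black path in $S$ that starts in the left part of $Q$ and
  contains a descent of $Q'$,
\item a black path in $S$ that starts in the right part of $Q$ and
  contains a descent of $Q'$.
\end{itemize}

\begin{lemma}\label{lem:fork}
  There exists $c_1>0$ such that the following holds. Let $u\ge2$ be an
  integer, let $Q$ be a gate of size $Lu$, and let $a\le e(Mu,MLu)$. Then
  either $\alpha(Q)\ge c_1a$, or there exists a gate $Q'$ of size $u$
  inside $Q$ such that $\lambda[\cY(Q,Q')]\ge c_1a$.
\end{lemma}

\begin{proof}
  Write $h=Mu$, $U=Lu=7Kh$ and $H=MU=Lh$. Choose the origin so that
  $Q=(S,0)$ with $S=\R\times[0,H]$. Cut $S$ into the layers
  $S_j=\R\times[(j-1)h,jh]$, $1\le j\le L$. The rectangle
  $P=[0,KH]\times[0,H]$ has a black top-down crossing with likelihood at
  least $a$.

  Call a path \emph{flat} if its vertical extent is at most $2h$ and its
  horizontal extent is at least $U$. To a top-down crossing $\gamma$ of
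  $P$ without flat subpath, we attach a \emph{type}
  $(x_0,X_1,\dots,X_L)$. Here $x_0\in u\Z$ is such that $\gamma$ starts in
  $[x_0,x_0+u)\times\{H\}$, and $X_j$ is the non-empty set of the
  $x\in u\Z$ such that $\gamma$ contains a descent of the gate $(S_j,x)$.
  The number of types is bounded by a constant. Therefore, either $P$
  contains a black flat path with likelihood $\gtrsim a$, or there is a
  type such that the event $\cT$ that some black crossing has this type
  satisfies $\lambda[\cT]\gtrsim a$. We distinguish three cases.

  \medskip\noindent\textit{Case 1: flat paths have likelihood
    $\gtrsim a$.}
  A flat path in $P$ crosses horizontally one of the rectangles
  $[ih,(i+6K)h]\times[jh,(j+3)h]\subset P$, with $i,j\in\Z$. One of them is
  thus crossed with likelihood $\gtrsim a$. Item~1 of
  Lemma~\ref{lem:glue}, with $t=3h$, extends its length to $3KH$. Item~2
  of Lemma~\ref{lem:arch} then gives $\alpha(Q)\gtrsim a$.

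  \medskip\noindent\textit{Case 2: some $X_j$ contains two points $x,x'$
    with $x'-x\ge5U$.}
  Let $v=2U-x_0$ and $Q'=(S_j,x+v)$. The translate of $\cT$ by $v$
  provides a black path starting in the right part of $Q$. The translate
  by $v-(x'-x)$ provides one starting in the left part. Both paths
  contain a descent of $Q'$. Hence $\lambda[\cY(Q,Q')]\gtrsim a$.

  \medskip\noindent\textit{Case 3: every $X_j$ has diameter less than
    $5U$.}
  Pick $x_j\in X_j$ for each $j\ge1$, and set $\phi(y)=x_j$ for
  $y\in[(j-1)h,jh]$, with either choice at the common endpoints. Define
  $\Phi$ as in Lemma~\ref{lem:graph}. We claim that every crossing
  $\gamma$ of our type satisfies
  \begin{equation}\label{eq:tube}
    |\Phi|\le33U\quad\text{on }\gamma.
  \end{equation}
  Indeed, any top-down crossing of $S_j$ contained in $\gamma$ starts at
  an abscissa within $6U$ of $x_j$. Now $\gamma$ contains a top-down
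  crossing of $S_j\cup S_{j+1}$, which is not flat. This gives
  $|x_j-x_{j+1}|\le13U$. Finally, a point of $\gamma\cap S_j$ belongs to a
  subpath of vertical extent exactly $2h$. This subpath is not flat, and
  it crosses a layer $S_i$ with $|i-j|\le2$. The abscissa of the point is
  thus within $U+6U+26U$ of $x_j$, which proves \eqref{eq:tube}.

  The rectangle given by Lemma~\ref{lem:graph} is crossed with
  likelihood at least $a$, because $\delta H\ge h$. We have
  $\delta H\ge200U$, and the oscillation of $\Phi$ on this rectangle is at
  most a constant times $U$. Hence, for some $x\in U\Z$, the event $\cE$
  that a black path in $S$ joins $\{\Phi\le x\}$ to $\{\Phi\ge x+199U\}$
  has likelihood $\gtrsim a$.

  Intersect $\cE$ with the translates of $\cT$ by $x+50U$ and $x+150U$.
  By \eqref{eq:tube}, we obtain two black top-down crossings of $S$, on
  which $\Phi-x$ belongs to $[17U,83U]$ and to $[117U,183U]$
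  respectively. Extend the path given by $\cE$ by a horizontal half-line
  going left from its first endpoint, and by one going right from its
  second endpoint. The extended path meets both crossings, and the
  half-lines meet neither. The two crossings are therefore joined by a
  black path, and a translate of $\cA_{34U}(S)$ occurs. Hence
  $\alpha(Q)\gtrsim a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $Q_*$ be a gate. A path is \emph{marked} (by $Q_*$) if it meets every
arch of $Q_*$, whatever the color of the arch. For a gate $Q=(S,x)$ with
$Q_*$ inside $Q$, define two events.
\begin{itemize}
\item $\cW(Q)$: there exist two marked black paths in $S$, starting
  respectively in the left part and in the right part of $Q$.
\item $\cU(Q)$: there exists a black descent of $Q$ that is not marked.
\end{itemize}
Being marked is a deterministic property of a path, so both events are
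increasing. Note that $\cU(Q_*)=\emptyset$.

\begin{lemma}\label{lem:three}
  There exists $C_1\ge1$ such that, if $Q_*$ is inside $Q'$ and $Q'$ is
  inside $Q$, then
  \begin{align}
    \lambda[\cY(Q,Q')]&\le4\max\big(\lambda[\cW(Q)],\lambda[\cU(Q')]\big),\label{eq:a}\\
    \min\big(\lambda[\cW(Q)],\lambda[\cU(Q)]\big)&\le C_1\alpha(Q),\label{eq:b}\\
    \min\big(\lambda[\cW(Q)],\alpha(Q_*)\big)&\le4\alpha(Q).\label{eq:c}
  \end{align}
\end{lemma}

\begin{proof}
  If every black descent of $Q'$ is marked, so are the two paths of a
  fork. Thus $\cY(Q,Q')\subset\cW(Q)\cup\cU(Q')$, which gives
  \eqref{eq:a}.

  On $\cW(Q)\cap\cU(Q)$, some black descent $\gamma$ of $Q$ avoids some
  arch $\beta$ of $Q_*$. The two marked paths meet $\beta$, so their union
  with $\beta$ contains an arch of $Q$. This arch meets $\gamma$, and hence
  $\gamma$ meets one of the marked paths. The middle part of $Q$ is then
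  joined to its left or right part by a black path in $S$. In other
  words, one of two given translates of $\cA_u(S)$ occurs, where $u$ is
  the size of $Q$. Item~1 of Lemma~\ref{lem:arch} gives \eqref{eq:b}.

  Finally, a black arch of $Q_*$ meets both marked paths. Thus
  $\cW(Q)\cap\cA(Q_*)\subset\cA(Q)$, which gives \eqref{eq:c}.
\end{proof}

Set $c_2=c_1/(16C_1)$. The point of the next proposition is that its
constants do not depend on $n$.

\begin{proposition}\label{prop:cascade}
  Let $u\ge2$ and $n\ge1$ be integers, and let $Q$ be a gate of size
  $L^nu$ such that $\alpha(Q)<c_2\,e(Mu,ML^nu)$. Then there exists a gate
  $Q_*$ of size $u$ inside $Q$ such that, for the marking by $Q_*$,
  \[
    \alpha(Q_*)\le4\alpha(Q)\quad\text{and}\quad\lambda[\cU(Q)]\le C_1\alpha(Q).
  \]
\end{proposition}

\begin{proof}
  Choose a finite $a\le e(Mu,ML^nu)$ such that $\alpha(Q)<c_2a$. Set
  $b=c_1a/(4C_1)$, so that $4\alpha(Q)<b$. Start from $Q_n=Q$. As long as
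  $k\ge1$ and $\alpha(Q_k)<b$, Lemma~\ref{lem:fork} provides a gate
  $Q_{k-1}$ of size $L^{k-1}u$ inside $Q_k$ such that
  \[
    \lambda[\cY(Q_k,Q_{k-1})]\ge c_1a=4C_1b.
  \]
  The construction stops at some index $m<n$, where $m=0$ or
  $\alpha(Q_m)\ge b$. We mark paths by $Q_*=Q_m$.

  Let $m<k\le n$, and assume that $\lambda[\cU(Q_{k-1})]<C_1b$. This is
  true for $k=m+1$, since $\cU(Q_m)$ is empty. Equation~\eqref{eq:a}
  implies
  \[
    \lambda[\cW(Q_k)]\ge C_1b>C_1\alpha(Q_k).
  \]
  Equation~\eqref{eq:b} then forces
  \[
    \lambda[\cU(Q_k)]\le C_1\alpha(Q_k)<C_1b.
  \]
  By induction, both displays hold for $k=n$. In particular
  $\lambda[\cW(Q)]>4\alpha(Q)$, and Equation~\eqref{eq:c} gives
  $\alpha(Q_m)\le4\alpha(Q)<b$. Therefore $m=0$, and $Q_*$ has the
  required properties.
\end{proof}

We now return to rectangles. Set $C_2=20KL$. Given $r\ge C_2$ and
$s\ge C_2r$, let $u=\lceil r/M\rceil$, so that $r\le Mu\le2r$. Let
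$H=ML^nu$, where $n\ge1$ is the integer such that $10KH\le s<10KLH$. We
keep this notation until the end of the proof of
Theorem~\ref{thm:high}. Item~3 of Lemma~\ref{lem:arch} and Item~2 of
Lemma~\ref{lem:glue} give
\begin{equation}\label{eq:rect}
  F(\rho s,s)\gtrsim_\rho\min\Big(\inf_Q\alpha(Q),\,e(r,s)\Big),
\end{equation}
where the infimum is over all the gates of size $L^nu$.

\begin{corollary}\label{cor:up}
  For $r\ge C_2$ and $s\ge C_2r$, we have
  \[
    F(\rho s,s)\gtrsim_\rho\min\big(F(6Kr,r),\,e(r,s)\big).
  \]
\end{corollary}

\begin{proof}
  Let $a$ be the minimum on the right. By Item~2 of
  Lemma~\ref{lem:arch}, every gate $Q_*$ of size $u$ satisfies
  $\alpha(Q_*)\gtrsim a$. By Proposition~\ref{prop:cascade}, every gate $Q$
  of size $L^nu$ satisfies $\alpha(Q)\gtrsim a$. We conclude by
  \eqref{eq:rect}.
\end{proof}

On a lattice, no hard crossing is needed at the initial scale.

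\begin{lemma}\label{lem:lattice}
  Let $r\ge C_2$. There exist $c'>0$ and $s'$, depending only on $K$, $G$
  and $r$, such that for every lattice model on $G$ and every $s\ge s'$,
  \[
    F(\rho s,s)\gtrsim_\rho\min\big(e(r,s),\,c'e(s/C_2,s)\big).
  \]
\end{lemma}

\begin{proof}
  Let $Q=(S,x)$ be a gate of size $U=L^nu$ with $\alpha(Q)<c_2e(r,s)$. By
  \eqref{eq:rect}, it suffices to show that
  $\alpha(Q)\gtrsim_{G,r}e(H)$. Take $Q_*$ as in
  Proposition~\ref{prop:cascade}, and let $\beta$ be the segment of length
  $4u$ between its left and right parts. This segment is an arch of
  $Q_*$. It meets at most $N$ edges, where $N\ge1$ depends only on $G$ and
  $u$.

  Let $w=\lfloor U/(2N+1)\rfloor$, which is at least $2$ when $s$ is
  large. The middle part of $Q$ contains the intervals $I_i$ with
  abscissas in $x+[2iw,(2i+1)w]$, for $0\le i\le N$. A segment of length
  $KH$ is covered by a bounded number of translates of $I_i$. Hence a
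  black descent starts from $I_i$ with likelihood $\gtrsim_Ne(H)$.

  Such a descent is either unmarked, or meets $\beta$ on a black edge.
  For an edge $g$ meeting $\beta$, let $\cD_{i,g}$ be the event that $g$ is
  black and joined to $I_i$ by a black path in $S$. There are two
  possibilities. Either $\lambda[\cU(Q)]\gtrsim_Ne(H)$, and we are done
  since $\lambda[\cU(Q)]\le C_1\alpha(Q)$. Or for each $i$ there is an edge
  $g_i$ with $\lambda[\cD_{i,g_i}]\gtrsim_Ne(H)$. In this case, two of the
  $N+1$ indices share the same edge $g$. Since $g\cap S$ is connected, the
  intersection of the two events implies a translate of $\cA_w(S)$.
  Item~1 of Lemma~\ref{lem:arch} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $K\ge1/\kappa$, so that $e(t)\ge\lambda(f_{t/\kappa}(\kappa))$. Fix
  $r\ge C_2$ such that $\inf_{t\ge r}e(t)>0$. For a lattice model, apply
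  Lemma~\ref{lem:lattice}. For a continuum model, non-degeneracy and (i)
  give $F(6Kr,r)>0$, and Corollary~\ref{cor:up} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm:high} and~\ref{thm:rot}}\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
  Take $K\ge1/\kappa$, so that $e(t)\to\infty$. It suffices to prove that
  for every $r\ge C_2$,
  \begin{equation}\label{eq:liminf}
    \liminf_{s\to\infty}F(\rho s,s)\gtrsim_\rho\inf_{t\ge r}e(t),
  \end{equation}
  and then to let $r$ tend to infinity. For a lattice model, this
  follows from Lemma~\ref{lem:lattice}, since $c'e(s/C_2,s)\to\infty$.

  For a continuum model, let $Q$ be a gate of size $L^nu$ with
  $\alpha(Q)<c_2e(r,s)$. Define $Q_*$ and $\beta$ as in the proof of
  Lemma~\ref{lem:lattice}. A black descent of $Q$ exists with likelihood
  $\gtrsim e(H)$. If it exists, then $\cU(Q)$ occurs or $\beta$ contains a
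  black point. By non-degeneracy and (i), the likelihood of the latter
  event has a finite bound that does not depend on $s$ or $Q$. For $s$
  large, we deduce that $C_1\alpha(Q)\ge\lambda[\cU(Q)]\gtrsim e(H)$. Thus
  all the gates of size $L^nu$ satisfy $\alpha(Q)\gtrsim e(r,s)$, and
  \eqref{eq:rect} gives \eqref{eq:liminf}.
\end{proof}

In the rest of this section, we assume invariance under a rotation of
angle $\pi/2$ or $2\pi/3$, and we take $K=34$. The model is then invariant
under a square or triangular lattice of translations, and every point
of the plane is within distance $1$ of this lattice.

\begin{lemma}\label{lem:rot}
  If $t\ge1$, $\ell\ge10t$ and $\ell,w\le\rho t$, then
  $e(t)\gtrsim_\rho\bar F(\ell,w)$.
\end{lemma}

\begin{proof}
  Consider an $\ell\times w$ rectangle, crossed with likelihood $a$. Stop
  a crossing when it first reaches distance $10t$ from its starting
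  point, and approximate its two endpoints using a bounded number of
  pairs. We find points $p,q$ with $|p-q|=10t$ such that the following
  event has likelihood $\gtrsim_\rho a$: a black path starts within $t/2$
  of $p$, ends within $t/2$ of $q$, and stays within $16t$ of $(p+q)/2$.

  Let $R$ be a $t\times Kt$ rectangle with center $z$, and let $\nu$ be a
  unit vector orthogonal to its ends. Applying a symmetry of the model
  to the event, we can assume that $(q-p)\cdot\nu\ge5t$ and that $(p+q)/2$
  is within $1$ of $z$. The path then stays within $17t$ of $z$, and its
  coordinate along $\nu$, measured from $z$, goes from at most $-t$ to at
  least $t$. Hence it contains a crossing of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
  The white set $\R^2\setminus\omega$ is a continuum model satisfying (i)
  and (ii). A rectangle is crossed if and only if it contains no white
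  path between its two other sides. The function $F$ of the white set is
  therefore $(\ell,w)\mapsto1/\bar F(w,\ell)$. Apply
  Corollary~\ref{cor:up} to the white set, with $9K$ in place of $K$, with
  $\rho=K$, and between two scales $10r$ and $s_2$. Taking inverses, we
  get
  \[
    \bar F(s_2,Ks_2)\lesssim\max\Big(\bar F(10r,540Kr),\sup_{10r\le t\le s_2}\bar F(9Kt,t)\Big).
  \]
  By Lemma~\ref{lem:rot}, there are thus constants $C_3\ge C_2$ and
  $C_4\ge1$ such that
  \begin{equation}\label{eq:dual}
    e(s_2)\le C_4\max\Big(e(r),\sup_{10r\le t\le s_2}\bar F(9Kt,t)\Big)
    \quad\text{for }C_3\le r\le s_2/C_3.
  \end{equation}

  We may assume that $\kappa\le1$. From now on, constants may depend on
  $G$, $\kappa$ and $\rho$, and $s$ is large in terms of these. Let $a$ be
  any finite number with $0<a\le\bar F(\kappa s,s)$, and set
  \[
    s_1=\frac{\kappa s}{10K},\qquad s_2=\frac{s_1}{20KC_2},\qquad s_3=\frac{s_2}{C_3}.
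  \]
  Lemma~\ref{lem:rot} gives a constant $c_3$ such that
  $e(s_3,2s_1)\ge c_3a$. Let $b=c_3a/(2C_4)$. We claim that
  \begin{equation}\label{eq:goal}
    F(4Ks_1,s_1)\gtrsim b.
  \end{equation}
  If $e(C_3,s_1)\ge b$, this follows from Lemma~\ref{lem:lattice}.
  Otherwise, choose $r\in[C_3,s_1]$ with $e(r)<b$, larger than half the
  supremum of such values. Then $r<s_3$ and $e(2r,s_1)\ge b$. By
  \eqref{eq:dual}, some $9Kt\times t$ rectangle with $10r\le t\le s_2$ is
  crossed with likelihood at least $b$. Using the lattice of
  translations, the same is true of every $8Kt\times2t$ rectangle with
  the same orientation. Item~2 of Lemma~\ref{lem:glue} gives
  $F(6Kr',r')\gtrsim b$ for $r'=20Kt$. Since $2r\le r'\le s_1/C_2$,
  Corollary~\ref{cor:up} yields \eqref{eq:goal}.

  A last application of Item~2 of Lemma~\ref{lem:glue}, with $t=s_1$,
  gives $F(\rho s,s)\gtrsim a$. We have proved that
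  $F(\rho s,s)\ge\bar F(\kappa s,s)/C$ for some constant $C$. The theorem
  follows with $\psi(p)=\lambda^{-1}(\lambda(p)/C)$. The behavior of $\psi$
  at $0$ and $1$ is read from the formula for $\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

We start from thin horizontal bands, and fold them by random shears
until every path of one color nearly fills a square. Each shear barely
moves a typical point. This allows us to restore positive association
by a very small random change of level. We write $B_r=[-r,r]^2$.

We use Pitt's theorem \cite{Pit82}: a Gaussian vector with non-negative
covariances is positively associated. It extends to a countable
Gaussian family $X$, and to events that are only increasing relative to
a Borel set of full measure. Indeed, approximate such an event from
inside by a compact set $C$ contained in this Borel set. Almost surely,
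the event contains $\{\exists Y\in C:X\ge Y\}$. By compactness, the latter
is the decreasing limit of the increasing events
$\{\exists Y\in C:X_i\ge Y_i\text{ for all }i\le k\}$, to which the theorem
applies.

\begin{proposition}\label{prop:field}
  Let $n\ge5$ and $\eps>0$. There exists a positively associated random
  function $\Psi:\R^2\to\R$, with a deterministic Lipschitz constant,
  whose law is invariant under all translations and under the
  reflections in both axes, and such that the following holds with
  probability at least $1-\eps$. If $\gamma$ is a path in $B_{1/2}$ on which
  $\Psi\ge-1/2$, or on which $\Psi\le1/2$, then the extents of $\gamma$ in
  any two perpendicular directions differ by at most $32/n$.
\end{proposition}

\begin{proof}
  \textit{Construction.}
  Let $\xi_0,\dots,\xi_{2n}$ be independent copies of the process
  $W(t+1)-W(t)$, where $W$ is a two-sided Brownian motion. This process
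  is stationary, with covariance $(1-|t|)_+$. Let $Z_1,\dots,Z_{2n}$ be
  standard Gaussian variables, independent of each other and of the
  $\xi_j$. Set $\chi(x)=\max(-1,\min(1,x))$. Given parameters
  $\sigma_j,m_j>0$, define
  \[
    g_j(x)=\int_{-1/2}^{1/2}\chi\big(\sigma_j\xi_j(m_jx+t)\big)\,dt.
  \]
  This function is $2m_j$-Lipschitz, with values in $[-1,1]$. For
  $1\le j\le2n$, consider the shear
  \[
    T_j(x,y)=
    \begin{cases}
      (x,\ y+g_j(x)/n)&\text{if $j$ is odd},\\
      (x+g_j(y)/n,\ y)&\text{if $j$ is even}.
    \end{cases}
  \]
  Define $\Psi_0(x,y)=g_0(y)$, and then
  \[
    \Psi_j=\Psi_{j-1}\circ T_j+\ell_{j-1}\sigma_jZ_j,
  \]
  where $\ell_{j-1}$ is a deterministic Lipschitz constant for
  $\Psi_{j-1}$, depending only on $m_0,\dots,m_{j-1}$. We take
  $\Psi=\Psi_{2n}$.

  The variables $g_j(2i/m_j)$, $i\in\Z$, are independent. Each takes the
  values $1$ and $-1$ with a positive probability that depends only on
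  $\sigma_j$. Set $\sigma_0=1$, and choose successively $m_0$ large,
  $\sigma_1$ small, $m_1$ large, and so on. In this way, we can ensure that
  with probability at least $1-\eps$,
  \begin{enumerate}[(a)]
  \item $\sum_{j\ge1}\ell_{j-1}\sigma_j|Z_j|<1/2$,
  \item each $g_j$ takes both values $\pm1$ in every subinterval of
    $[-2,2]$ of length $\eta=n^{-2}$.
  \end{enumerate}

  \noindent\textit{Invariance and association.}
  The law of $g_j$ is invariant under translations, under $x\mapsto-x$,
  and under a change of sign. Hence the law of $T_j$ is invariant under
  conjugation by translations and by the two reflections. Since
  $\Psi_{j-1}$, $T_j$ and $Z_j$ are independent, the invariance of $\Psi_j$
  follows by induction.

  The variables $\xi_0(t)$, $Z_j+\xi_j(t)$ and $Z_j-\xi_j(t)$, for
  $t\in\mathbb Q$ and $j\ge1$, form a Gaussian family with non-negative
  covariances. Consider two realizations with continuous $\xi_j$, the
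  second (written with primes) being at least the first in all these
  coordinates. Then $|\xi_j'-\xi_j|\le Z_j'-Z_j$ everywhere, so that
  $|T_j'-T_j|\le\sigma_j(Z_j'-Z_j)$. We have $\Psi_0'\ge\Psi_0$, and
  $\Psi_{j-1}'\ge\Psi_{j-1}$ implies
  \[
    \Psi_j'\ge\Psi_{j-1}\circ T_j'+\ell_{j-1}\sigma_jZ_j'
    \ge\Psi_{j-1}\circ T_j+\ell_{j-1}\sigma_jZ_j=\Psi_j.
  \]
  Thus $\Psi$ is a non-decreasing function of the family, and it is
  positively associated.

  \medskip\noindent\textit{Shape of the paths.}
  Assume (a) and (b), and let $\gamma$ be as in the statement. Set
  $\gamma_{2n}=\gamma$ and $\gamma_{j-1}=T_j(\gamma_j)$. All these paths lie
  in $B_2$. We call \emph{$j$-extent} the horizontal extent if $j$ is odd,
  and the vertical extent if $j$ is even. It is preserved by $T_j$. Let
  $\Sigma_j$ be the segment of length $2/n$, centered at the origin, in the
  direction in which $T_j$ moves points. Diameters and Hausdorff
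  distances are taken for the supremum norm.

  By (a), the function $\Psi_0$ omits one of the values $\pm1$ on
  $\gamma_0$. By (b), the $0$-extent of $\gamma_0$ is less than $\eta$. This
  proves the case $j=1$ of the following statement.
  \begin{description}
  \item[(P$_j$)] Every subpath of $\gamma_{j-1}$ with $j$-extent at most
    $\eta$ has diameter at most $\eta$.
  \end{description}
  Assume (P$_j$), and let $\pi$ be a subpath of $\gamma_j$ with $j$-extent
  exactly $\eta$. Then $T_j(\pi)$ has diameter at most $\eta$, while $g_j$
  takes all the values in $[-1,1]$ along $\pi$. Therefore
  \begin{equation}\label{eq:segment}
    d_{\mathrm H}(\pi,z+\Sigma_j)\le\eta\quad\text{for every }z\in T_j(\pi).
  \end{equation}
  In particular, the $(j+1)$-extent of $\pi$ is at least $2/n-2\eta>\eta$. A
  subpath of $\gamma_j$ with $(j+1)$-extent at most $\eta$ thus contains no
  such $\pi$, and its $j$-extent is less than $\eta$. This proves
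  (P$_{j+1}$). Hence (P$_j$) and \eqref{eq:segment} hold for all $j$.

  Let $k$ be the largest index such that $\gamma_k$ has $k$-extent less
  than $\eta$. For $j>k$, every point of $\gamma_j$ belongs to a subpath
  with $j$-extent exactly $\eta$. Equation~\eqref{eq:segment} then gives
  $d_{\mathrm H}(\gamma_j,\gamma_{j-1}+\Sigma_j)\le\eta$. Summing over $j$,
  we get
  \[
    d_{\mathrm H}(\gamma,\gamma_k+\Sigma)\le2/n,
    \quad\text{where }\Sigma=\Sigma_{k+1}+\dots+\Sigma_{2n}.
  \]
  The set $\Sigma$ is a filled rectangle, possibly degenerate, whose side
  lengths differ by at most $2/n$. If $k=0$, then $\Sigma=B_1$, which is
  impossible because $\gamma\subset B_{1/2}$ and $n\ge5$. Hence $k\ge1$. By
  (P$_k$), the path $\gamma_{k-1}$ has diameter at most $\eta$, so
  $\gamma_k$ lies within $1/n+\eta$ of a point. It follows that $\gamma$ is
  within Hausdorff distance $5/n$ of a filled square, and thus within
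  $8/n$ for the Euclidean norm. A square has the same extent in any two
  perpendicular directions, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
  The linear parts of the elements of $\Gamma$ form a group whose only
  possible rotations are $\pm\mathrm{Id}$. In suitable orthonormal
  coordinates, this group is contained in the one generated by the
  reflections in the two axes. Let $\tau=1/(2\rho)$, choose $n\ge5$ such
  that
  \[
    32/n<\tau\min(\rho-1,1-\kappa),
  \]
  and take $\Psi$ as in Proposition~\ref{prop:field}. Declare an edge of
  $G$ with midpoint $z$ to be black if $\Psi(\tau z/s)>0$. This model is
  positively associated and $\Gamma$-invariant.

  The edges and the faces of $G$ have bounded diameter. Every black
  point is thus within bounded distance of the midpoint of a black edge.
  Likewise, every point of a white path not contained in a face is
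  within bounded distance of the midpoint of an edge that is not black.
  Rescale the plane by $\tau/s$. Since $\Psi$ is Lipschitz, for $s$ large
  we have $\Psi\ge-1/2$ on black paths, and $\Psi\le1/2$ on white paths of
  diameter at least $\tau$.

  Fix a $\rho s\times s$ or a $\kappa s\times s$ rectangle. After rescaling,
  it lies in a translate of $B_{1/2}$. By stationarity, the conclusion of
  Proposition~\ref{prop:field} holds in this translate with probability
  at least $1-\eps$. Assume that it does. A black crossing of the first
  rectangle would have extents $\rho\tau$ and at most $\tau$ in two
  perpendicular directions, which is excluded. If the second rectangle
  were not crossed, it would contain a white path with extents $\tau$ and
  at most $\kappa\tau$, which is also excluded. Hence
  $\bar f_s(\rho)\le\eps$ and $f_s(\kappa)\ge1-\eps$.
\end{proof}

\begin{thebibliography}{Ope26}

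\bibitem[AK70]{AK70}
D.~V. Anosov and A.~B. Katok.
\newblock New examples in smooth ergodic theory. {E}rgodic diffeomorphisms.
\newblock {\em Transactions of the Moscow Mathematical Society}, 23:1--35, 1970.

\bibitem[BR06]{BR06}
B.~Bollob\'as and O.~Riordan.
\newblock The critical probability for random {V}oronoi percolation in the plane is 1/2.
\newblock {\em Probability Theory and Related Fields}, 136(3):417--468, 2006.

\bibitem[BR10]{BR10}
B.~Bollob\'as and O.~Riordan.
\newblock Percolation on self-dual polygon configurations.
\newblock In {\em An Irregular Mind}, volume~21 of {\em Bolyai Society Mathematical Studies}, pages 131--217. Springer, 2010.

\bibitem[KT23]{KT23}
L.~K\"ohler-Schindler and V.~Tassion.
\newblock Crossing probabilities for planar percolation.
\newblock {\em Duke Mathematical Journal}, 172(4):809--838, 2023.

\bibitem[Ope26]{Ope26}
OpenAI.
\newblock Cardy's formula for critical {P}oisson--{V}oronoi percolation.
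\newblock Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pit82]{Pit82}
L.~D. Pitt.
\newblock Positively correlated normal variables are associated.
\newblock {\em The Annals of Probability}, 10(2):496--499, 1982.

\bibitem[Rus78]{Rus78}
L.~Russo.
\newblock A note on percolation.
\newblock {\em Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete}, 43(1):39--48, 1978.

\bibitem[SW78]{SW78}
P.~D. Seymour and D.~J.~A. Welsh.
\newblock Percolation probabilities on the square lattice.
\newblock {\em Annals of Discrete Mathematics}, 3:227--245, 1978.

\bibitem[Tas16]{Tas16}
V.~Tassion.
\newblock Crossing probabilities for {V}oronoi percolation.
\newblock {\em The Annals of Probability}, 44(5):3385--3398, 2016. arXiv:1410.6773.

\end{thebibliography}

\end{document}
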